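\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{claim}{Claim}[thm]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{observation}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\cost}{cost}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Ore's conjecture on $k$-critical graphs holds for all large $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f_k(n)$ be the minimum number of edges in a $k$-critical graph on $n$ vertices. Dirac asked for its value in 1957, and Ore conjectured the answer in 1967. Kostochka and Yancey determined $f_k(n)$ for $n\equiv1\pmod{k-1}$, which left an additive gap of up to about $k^2/8$ in the other residue classes. We close this gap for all sufficiently large $k$ and all $n$. If $n\ge k$, $n\neq k+1$, and $n-1=a(k-1)+p$ with $1\le p\le k-1$, then
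$f_k(n)=a\big(\binom k2-1\big)+p(k-1)-\binom p2$.
This proves Ore's conjecture for all large $k$. As a corollary, the conjecture can fail for only finitely many pairs $(k,n)$.
\end{abstract}

\section{Introduction}

A graph is \emph{$k$-critical} if it has chromatic number $k$ and all of its proper subgraphs are $(k-1)$-colorable. Every graph that needs $k$ colors contains one, so a lower bound on the size of $k$-critical graphs is a coloring theorem for sparse graphs. For $k\ge4$, such graphs exist on $n$ vertices exactly when $n=k$ or $n\ge k+2$. Dirac \cite{Dirac} asked for their minimum number of edges, $f_k(n)$; see also \cite[Problem 5.3]{JT}. Gallai found the first values.

\begin{thm}[Gallai 1963 \cite{Gallai}]\label{thm:Gallai}
If $k\ge4$ and $k+2\le n\le 2k-1$, then $f_k(n)=\frac12\big((k-1)n+(n-k)(2k-n)\big)-1$.
\end{thm}

Kostochka and Stiebitz \cite{KS} showed that $f_k(2k)=k^2-3$. Haj\'os' construction gives
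\begin{equation}\label{eq:Hajos}
f_k(n+k-1)\le f_k(n)+\binom k2-1,
\end{equation}
and Ore believed that nothing does better.

\begin{conj}[Ore 1967 \cite{Ore}]\label{conj:Ore}
Equality holds in \eqref{eq:Hajos} whenever $k\ge4$, $n\ge k$ and $n\ne k+1$.
\end{conj}

The main advance on this conjecture is due to Kostochka and Yancey.

\begin{thm}[Kostochka and Yancey 2014 \cite{KY}]\label{thm:KY}
If $k\ge4$, then $f_k(n)\ge\left(\frac k2-\frac1{k-1}\right)n-\frac{k(k-3)}{2(k-1)}$, with equality when $n\equiv1\pmod{k-1}$.
\end{thm}

They later characterized the graphs attaining this bound \cite{KY2}. Their results settle Conjecture \ref{conj:Ore} for $k\in\{4,5\}$, for $n\equiv1\pmod{k-1}$, and for three further residue classes with $k\in\{6,7\}$. Gould, Larsen and Postle \cite{GLP} showed for $k\ge33$ that graphs near the bound contain linearly many disjoint copies of $K_{k-2}$. Kelly and Postle \cite{KP} proved a much stronger bound when large cliques are absent. For recent work on list coloring see \cite{Bradshaw}. In the general residue class, the conjectured value exceeds Theorem \ref{thm:KY} by up to about $k^2/8$. We prove that it is correct.

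\begin{thm}\label{thm:Main}
There is a constant $k_0$ with the following property. Let $k\ge k_0$, $n\ge k$ and $n\ne k+1$, and write $n-1=a(k-1)+p$ with $1\le p\le k-1$. Then
\[f_k(n)=a\left(\binom k2-1\right)+p(k-1)-\binom p2 .\]
In particular, Conjecture \ref{conj:Ore} holds for every $k\ge k_0$.
\end{thm}

The upper bound follows from \eqref{eq:Hajos} and the known values for $n\le2k$, so only the lower bound needs proof. We do not compute $k_0$, and the proof says nothing about smaller $k$. However, for each fixed $k$ the conjecture has at most $k^3/12$ exceptions \cite{KY}, which gives the following.

\begin{coro}
Conjecture \ref{conj:Ore} holds for all but finitely many pairs $(k,n)$.
\end{coro}

We use the potential method of Kostochka and Yancey in the language of critical extensions, edge-additions and cloning from \cite{KY,GLP}, with three changes. First, the linear potential is replaced by the conjectured function itself, which is subadditive. Second, the counterexample is chosen to violate the bound by as much as possible, so that reductions may add a vertex. Third, discharging is replaced by a stability version of Theorem \ref{thm:KY} (Lemma \ref{lem:Leaf}) and a decomposition into cliques.

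\subsection{Outline of Paper and Notation}

Section \ref{sec:Prelim} collects arithmetic and coloring lemmas. Section \ref{sec:Ext} chooses a counterexample and defines the cost of a chain of extensions. Section \ref{sec:Edge} finds small edge-additions and proves the stability lemma. Section \ref{sec:Clone} excludes large cliques of vertices of minimum degree. Sections \ref{sec:Dec} and \ref{sec:Blocks} describe critical graphs with at most $k^2$ vertices. Section \ref{sec:Proof} completes the proof.

Put $q=k-1$. \emph{Critical} means $k$-critical, and a \emph{coloring} is a proper $q$-coloring. Critical graphs are $2$-connected and $q$-edge-connected. We write $|W|$ and $e(W)$ for the numbers of vertices and edges of $W$. For a vertex set $S$, the numbers of edges inside $S$, meeting $S$, and leaving $S$ are $e(S)$, $e^*(S)$ and $\partial(S)$. The \emph{excess} of a vertex is $\ex(v)=\deg(v)-q$, and the excess of a set is the sum over its vertices. A vertex of excess $0$ is \emph{low}. \emph{Twins} are vertices with the same closed neighborhood, and a \emph{cluster} is a maximal set of low twins. Residues are taken in $\{0,\dots,q-1\}$, and the \emph{level} of $W$ is the residue of $|W|-1$.

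We argue by contradiction along an infinite sequence of values of $q$. All statements are for large $q$, and asymptotic notation refers to this sequence. Put $\Lambda=(\log q)^{61}$.

\section{Preliminaries}\label{sec:Prelim}

For $m\ge0$ with residue $r$, define
\[g(m)=\tfrac12\big((q+1)m+r(q-r)\big)-\lceil m/q\rceil .\]
Theorem \ref{thm:Main} says that $f_k(n)=g(n-1)+1$. We have $g(m+q)=g(m)+g(q)$, and $g(m+1)-g(m)=q-r$ if $r\ne0$. Also $g(q+1-x)=g(q)-\binom x2$ for $1\le x\le q$. A critical graph $W$ of level $\ell$ with at most $g(|W|-1)+1+s$ edges has total excess at most $\ell(q-\ell)+|W|+2s$.

For a list of nonnegative integers, put $\sigma(m_1,\dots,m_h)=\sum g(m_i)-g(\sum m_i)$. This depends only on the residues, and zero residues contribute nothing. For nonzero residues $r,r'$,
\begin{equation}\label{eq:sigma}
\sigma(r,r')=\begin{cases}rr'-1&\text{if }r+r'\le q,\\ (q-r)(q-r')&\text{if }r+r'>q.\end{cases}
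\end{equation}
So $\sigma\ge0$, and $\sigma$ does not increase when entries are merged or deleted.

\begin{lemma}\label{lem:Sigma}
Consider a list whose sum has residue $\ell$.
\begin{enumerate}
\item If $\sigma<\min\{q-2,\,q-\ell-1\}$, then the residues of the entries sum to exactly $\ell$.
\item If $\sigma<\ell-2$, then the entries are congruent to $-j_i$, where $j_i\ge0$, $\sum j_i=q-\ell$ and $\sigma=\sum_{i<l}j_ij_l$.
\item If $\ell$ and $q-\ell$ are $\Omega(q)$ and $\sigma\le\eps q^2$ with $\eps\ge1/q$, then one entry has residue $\ell+O(\eps q)$, and the distances from the other entries to $q\mathbb Z$ sum to $O(\eps q)$.
\end{enumerate}
If $\ell\neq0$ and the first two hypotheses both hold, then exactly one entry has nonzero residue.
\end{lemma}
\begin{proof}
If some nonzero residues sum to a multiple of $q$, then $\sigma\ge q-2$. So this does not happen in the first two parts. For the first, add the residues one at a time. If the total ever passes a multiple of $q$, then on the last occasion it lands on a residue $\ell'\le\ell$, and $\sigma\ge q-\ell'-1$. For the second, every split of the list into two parts with nonzero residues falls under the second case of \eqref{eq:sigma}, and we use induction.

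For the third, \eqref{eq:sigma} gives $\sigma(m,m')\ge\|m\|\|m'\|-1$, where $\|\cdot\|$ is the distance to $q\mathbb Z$. Thus every sublist has sum within $O(\eps q)$ of $0$ or $\ell$ modulo $q$, and exactly one entry is near $\ell$. Now add the other entries of each sign one at a time.
\end{proof}

Haxell \cite{Haxell} proved that if the vertices of a graph of maximum degree $\Delta$ are partitioned into sets of size at least $2\Delta$, then some independent set meets all of these sets. The next proof adapts an argument of Aharoni, Berger and Ziv \cite{ABZ}.

\begin{lemma}\label{lem:Haxell}
Suppose that the uncolored vertices of a partially colored graph are partitioned into cliques $U_i$. Let $\Gamma_i$ be a set of $|U_i|$ colors, and let $\Delta\ge1$. Suppose that each vertex of $U_i$ has at most $\Delta$ neighbors outside $U_i$ that are uncolored or colored from $\Gamma_i$. Suppose also that each color of $\Gamma_i$ is missing from the neighborhoods of at least $10\Delta$ vertices of $U_i$. Then the coloring extends to the whole graph.
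\end{lemma}
\begin{proof}
Color as many vertices as possible, using $\Gamma_i$ on $U_i$. Suppose that $v_1\in U_1$ is left uncolored, and let $c\in\Gamma_1$ be unused on $U_1$. For every other $U_i$ on which $c$ is used, let $v_i\in U_i$ have color $c$. Call $u\in U_i$ a candidate if no originally colored neighbor of $u$ has color $c$, and the color of $u$, if any, is on no neighbor of $v_i$ outside $U_i$. Each of these cliques has at least $9\Delta$ candidates.

Candidates in $U_i$ and $U_l$, $i\ne l$, conflict if they are adjacent, or if they have the same color and $v_iv_l$ is an edge. Each has at most $2\Delta$ conflicts. By Haxell's theorem we can choose candidates $u_i$ with no conflicts. Give $c$ to $u_i$, and, if $u_i\ne v_i$, give the former color of $u_i$, if any, to $v_i$. The coloring is proper and has one more colored vertex, a contradiction.
\end{proof}

\begin{lemma}\label{lem:Match}
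Let $D\subseteq N$ be nonempty vertex sets in a critical graph with $|N[u]\triangle N|\le|D|/100$ for all $u\in D$. If half of the vertices of $D$ have excess at most $t$, where $1\le t\le|D|/100$ is an integer, then $D$ contains a clique on at least $|D|-4t-4$ vertices.
\end{lemma}
\begin{proof}
Otherwise $D$ contains $2t+2$ disjoint nonadjacent pairs. Color the graph outside $D$. Each pair has at most $q-0.9|D|$ colored neighbors, so we can make the pairs monochromatic with distinct colors. At most $|D|/20$ vertices are complete to fewer than $t+1$ pairs. So at least $|D|/4$ uncolored vertices have excess at most $t$ and see $t+1$ repeated colors. Color these last. Every vertex of $D$ has more neighbors among them than its excess, so greedy coloring succeeds, a contradiction.
\end{proof}

We use the following theorem of Kelly and Postle \cite{KP}. There is $\eps_0>0$ such that the following holds for large $k$. If every list has size $k-1$, a graph is not colorable from its lists while all its proper subgraphs are, and its clique number is at most $\omega\le k-\log^{10}k$, then its average degree is at least $(1+\eps_0)(k-1)-\eps_0\omega-1$.

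\begin{defn}
A \emph{$\beta$-clique} is a clique with at least $q-\beta$ vertices and excess at most $\beta q$.
\end{defn}

\begin{lemma}\label{lem:KP}
A critical graph $W$ of average excess at most $t\le\sqrt q$ has a $\beta$-clique with $\beta=O(t+\log^{10}q)$.
\end{lemma}
\begin{proof}
Let $\beta$ be an integer that is a large constant times $t+\log^{10}q$, and suppose that there is no $\beta$-clique. Delete a maximal family of disjoint $(q-\beta)$-cliques, leaving a set $S$. Each deleted clique has excess more than $\beta q$, so $|S|\ge|W|/2$ and $\partial(S)\le3t|W|$. Hence $2e^*(S)\le(q+8t)|S|$.

Let $\emptyset\ne S'\subseteq S$. Color $W-S'$, and take a minimal $P\subseteq S'$ to which the coloring does not extend. Take independent new vertices $z_1,\dots,z_q$ with disjoint lists of size $q$. For each of their $q^q$ colorings add a copy of $W[P]$, with these $q$ colors as every list. Join a vertex of the copy to $z_i$ if the original vertex has a neighbor of color $i$ outside $S'$. The result is not colorable from its lists. A minimal uncolorable subgraph contains all or none of the vertices of each copy, so its average degree is at most $2(e(P)+e(P,W-S'))/|P|$. By the theorem of Kelly and Postle, this is at least $q+\eps_0\beta-1$. Removing such sets $P$ from $S$ one at a time gives $2e^*(S)\ge(q+\eps_0\beta-1)|S|$, a contradiction.
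\end{proof}

When the vertex set is partitioned into $b$ \emph{blocks} $B_i$, an edge between two blocks is a \emph{cross edge}. We write $\mu$ for $b$ plus $1/q$ times the number of cross edges.

\begin{lemma}\label{lem:Flex}
Let a critical graph $W$ be partitioned into blocks, with $\mu=o(q)$.
\begin{enumerate}
\item If $10\sqrt{\mu/q}\le\eta\le1/2$, then each vertex $w$ has at least $q-20\mu/\eta$ neighbors in its own block or more than $(1-\eta)q$ in another.
\item Let $D$ be a set in which every independent subset meets $o(q)$ cross edges. Define $\mu'$ like $\mu$, counting only the cross edges that miss $D$. If $w\in D$ and some coloring of $W-w$ omits $\Omega(q)$ colors on $D$, then $w$ has $q-O(\mu')$ neighbors in its own block.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that the first part fails, and color $W-w$. Some color $c$ is on no neighbor of $w$ in its own block and meets at most $\eta q/10$ cross edges. For each block $B_l$ in which $w$ has a neighbor of color $c$, choose in turn a new color $\alpha_l$ such that:
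\begin{itemize}
\item $w$ has no neighbor of color $\alpha_l$ in $B_l$, and no cross edge joins the colors $c$ and $\alpha_l$;
\item the vertices of color $\alpha_l$ in $B_l$ meet at most $10\partial(B_l)/(\eta q)$ cross edges, and have no neighbor of color $\alpha_i$ in $B_i$ for any earlier $i$.
\end{itemize}
At least $\eta q$ colors satisfy the first requirement, and the others exclude at most $\eta q/5+\mu+20\mu/\eta<\eta q$ colors. Exchange $c$ and $\alpha_l$ inside each $B_l$. The coloring stays proper and $w$ can receive $c$, a contradiction.

For the second part take $\eta$ to be a small constant. Choose $c$ by counting only the cross edges that miss $D$, and choose each $\alpha_l$ among the colors omitted on $D$.
\end{proof}

\section{Critical Extensions}\label{sec:Ext}

Suppose that Theorem \ref{thm:Main} fails for infinitely many $q$. For each such $q$, consider the critical graphs $W$ with $e(W)\le g(|W|-1)$, and write $|W|-1=aq+p$ with $1\le p\le q$. Fix the least possible $a$. Let $\delta\ge1$ be the largest value of $g(|W|-1)+1-e(W)$ for this $a$, and call the graphs attaining it \emph{extremal}.

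Choose an extremal graph $G$ with $p=1$ if possible, and otherwise with $p$ as large as possible. Subject to this, let $G$ have as many pairs of twins as possible. From now on $a$ and $p$ refer to $G$, and
\[n=|G|=aq+p+1,\qquad j=q-p .\]
Theorems \ref{thm:Gallai} and \ref{thm:KY} give $a\ge2$ and $j\ge1$. Passing to a subsequence, we assume that $p/q$ converges and that $p<\Lambda$ holds always or never.

Call an integer $m$ \emph{large} if $m>aq$. Put $\hat g(m)=g(m)-\delta$ if $m$ is large and $\hat g(m)=g(m)$ otherwise. The \emph{slack} of a critical graph $W$ with $|W|\le n+1$ is
\[s(W)=e(W)-\hat g(|W|-1)-1\ge0 .\]
The \emph{deficiency} of a nonempty vertex set is $\df(R)=g(|R|-1)-e(R)$.

\begin{defn}
Let $W$ be critical and $\emptyset\ne R\subsetneq V(W)$. Color $W[R]$, identify each color class to a vertex, and make these vertices a clique. The result is not colorable, and any critical subgraph $W_1$ of it is an \emph{extension} of $R$. Its \emph{core} is its set of identified vertices, and its other vertices form its \emph{piece} $P$. Both are nonempty. The extension is \emph{spanning} if $R\cup P=V(W)$.

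For each edge of $W_1$ meeting $P$, choose an edge of $W$ that it comes from, and call the chosen edges \emph{used}. If the core has size $x$, the \emph{incompleteness} is $\iota=e(R\cup P)-e(R)-e(W_1)+\binom x2$. It counts every unused edge of $W[R\cup P]$ that meets $P$.
\end{defn}

\begin{defn}
Extending $R$, then $R\cup P$, and so on until $V(W)$ is exhausted gives a \emph{chain} $W_1,\dots,W_r$ from $R$, with pieces $P_i$, core sizes $x_i$ and incompletenesses $\iota_i$. Fix $m\le|R|$; unless stated otherwise, $m=|R|-1$. The \emph{entries} of the chain are $m$ and the numbers $|W_i|-1$ and $q+1-x_i$. With $\sigma$ evaluated on this list, the \emph{cost} is
\[\cost=r-1+\sigma+\sum_i\big(s(W_i)+\iota_i\big).\]
\end{defn}

An entry is \emph{nonzero} if its residue is. In a longest chain from $R$, every extension of $V(W)-P_r$ is spanning and completes another longest chain.

We often transfer degrees from $W_i$ to $W$ as follows. An edge of $W$ at a vertex of $P_i$ is used by $W_i$, counted by some $\iota_l$, or used by a later $W_l$. That graph $W_l$ uses edges at only $x_l$ of the earlier color classes, and so at no more than $x_l$ vertices of any earlier clique.

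\begin{lemma}\label{lem:Chain}
Let $|W|\le n$ and $N=m+|W|-|R|$. The entries sum to $N+rq$, the number $\lambda$ of large entries is at most one, and
\[e(W)-e(R)=g(N)-\hat g(m)+1+\cost-\delta\lambda .\]
\end{lemma}
\begin{proof}
Any two of $m,|W_1|-1,\dots,|W_r|-1$ sum to at most $n+q-1<2aq+2$, so $\lambda\le1$. The $i$th extension adds $\hat g(|W_i|-1)+1+s(W_i)+g(q+1-x_i)-g(q)+\iota_i$ edges. Sum over $i$.
\end{proof}

Often $R$ comes from an \emph{initial} critical graph $W_0$ with $m+1$ vertices, and $e(R)=e(W_0)-t+\iota_0$. Here $t$ is the number of edges added to form $W_0$, and $\iota_0$ counts the edges of $W[R]$ that were dropped. We then regard $W_0$ as the first graph of the chain, with piece $P_0=R$, and include $s(W_0)+\iota_0$ in the cost.

\begin{coro}\label{cor:Cost}~
\begin{enumerate}
\item In $G$ we have $e^*(S)\ge g(|S|)-\delta$ for $S\subsetneq V(G)$. Every chain from $R$ has $\cost\le\df(R)$, with strict inequality if $|R|>q$ and $\df(R)<p-2$.
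\item If $W$ has level $0$, then $\cost=s(W)+\df(R)$.
\item With an initial graph, $\cost\le s(W)+g(|W|-1)-g(N)+t-1$. This is strict if $W=G$ and no entry is large.
\end{enumerate}
\end{coro}
\begin{proof}
Rearrange Lemma \ref{lem:Chain}, using $m=0$ for the bound on $e^*(S)$. An entry can be large only if $|W|-1$ is. If $W=G$ and $|R|>q$, a large entry in the first part has residue between $1$ and $p-1$, which forces $\sigma\ge p-2$.
\end{proof}

\begin{defn}
An \emph{edge-addition} in $W$ is a set $F$ of non-edges such that $W+F$ has a critical subgraph $W_0$ with fewer vertices than $W$. Its \emph{chains} are the chains from $V(W_0)$ with initial graph $W_0$. They cost at most $s(W)+|F|-1$.
\end{defn}

\begin{lemma}\label{lem:No1}
No extremal graph on $n$ vertices has an edge-addition of size $1$.
\end{lemma}
\begin{proof}
Its chain would have cost $0$ and a large entry. Then $\sigma\ge p-2$ forces $p=2$, and the graph with the large entry is extremal with $aq+2$ vertices. This contradicts the choice of $G$.
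\end{proof}

Call a graph \emph{$G$-proper} if it is isomorphic to a subgraph of $G$ and has fewer than $n$ vertices. Such a graph stays colorable when any one edge is added.

\section{Edge-Additions}\label{sec:Edge}

\begin{lemma}\label{lem:Gadget}
Let $K$ be a $\beta$-clique in a critical graph $W$, where $1\le\beta\le q^{0.01}$, and let $3\beta\le\theta\le q^{0.1}$. There are
\begin{itemize}
\item a set $K^\circ\subseteq K$ containing all but $O(\beta^2)$ of the vertices of $K$ of excess at most $\theta$, and no others,
\item a set $M$ of $O(\beta)$ vertices outside $K$ that are complete to $K^\circ$, and
\item a set $F$ of $O(\beta^4\theta^2)$ pairs outside $K$,
\end{itemize}
such that adding $F$ and deleting all edges from $K^\circ$ to $W-K-M$ gives an uncolorable graph $W'$.
\end{lemma}
\begin{proof}
Put $b=4\beta+2$, and call a vertex of $K$ \emph{quiet} if it has excess at most $3\beta$. At least $q/2$ vertices are quiet, and each has fewer than $b$ neighbors outside $K$. Start with $M=\emptyset$ and $K^\circ=\{v\in K:\ex(v)\le\theta\}$. While some vertex outside $K\cup M$ has fewer than $b$ non-neighbors in $K^\circ$, add it to $M$ and delete those non-neighbors from $K^\circ$. This stops with $|M|<b$, because a quiet vertex survives.

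Take $2b$ quiet vertices of $K^\circ$. At most $2b$ vertices outside $K\cup M$ are adjacent to more than $b$ of them. For each such vertex add $b$ of its non-neighbors in $K^\circ$. We get $A\subseteq K^\circ$ of size $O(\beta^2)$ in which every vertex outside $K\cup M$ has at least $b$ non-neighbors. Let $F$ make $Z=N(A)-K-M$ a clique.

Given a coloring of $W'$, we try to color $W$ by permuting the colors on $K^\circ$. If this fails, Hall's theorem gives $U\subseteq K^\circ$ and a nonempty color set $\Gamma$ with $|U|+|\Gamma|=|K^\circ|+1$, such that every vertex of $U$ sees every color of $\Gamma$ outside $K\cup M$. Since $|\Gamma|\le\theta+\beta+1$, the set $U$ contains a quiet vertex. So $|\Gamma|<b$ and $|K^\circ-U|<b$. But each color appears at most once on $Z$, so it is missed by at least $b$ vertices of $A$. This is a contradiction.
\end{proof}

\begin{coro}\label{cor:Add}
Let $W\ne K_{q+1}$ be a critical graph with a $\beta$-clique, $1\le\beta\le q^{0.01}$. Then $W$ has an edge-addition of size at most $q^{0.93}$. Moreover, $W$ has an edge-addition of size $O(\beta^6)$ or two nonadjacent vertices with $q/2$ common neighbors.
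\end{coro}
\begin{proof}
If $|K\cup M|\le q$, then the vertices of $K^\circ$ have degree less than $q$ in $W'$, so $F$ is an edge-addition. Otherwise we can complete $q+1$ vertices of $K\cup M$ to a clique by adding $O(\beta^2q/\theta+\beta^3)$ edges, and the ends of each added edge are complete to $K^\circ$. Use $\theta=q^{0.1}$ for the first statement and $\theta=3\beta$ for the second.
\end{proof}

\begin{observation}[\cite{KY}]\label{obs:Twin}
If a critical graph has no edge-addition of size $1$, then the low vertices of any $q$-clique have the same neighbor outside it.
\end{observation}

Indeed, suppose that two of them have different outside neighbors. Delete the two, join those neighbors, and color the result. The coloring extends to the deleted vertices.

We now prove the stability lemma. The pairing of edges in its proof comes from \cite{KY}.

\begin{lemma}\label{lem:Leaf}
Let $W$ be a critical graph of level $0$ with $|W|\le n$ and $s=s(W)\le q/100$. Let $M$ be a set of between $1$ and $q$ vertices such that $W-M$ stays colorable when any one edge is added. Then $W-M$ contains a clique with at least $q+1-|M|$ vertices and excess at most $2s$ in $W$.
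\end{lemma}
\begin{proof}
We use induction on $|W|$. The case $W=K_{q+1}$ is clear. By Lemma \ref{lem:Sigma}, in a chain of cost less than $q-2$ every graph has level $0$ and every core has size $1$. A clique of excess at most $2s(W_r)$ in the last graph, avoiding its core, has excess at most $2s(W_r)+\iota_r$ in $W$.

Suppose that $W$ has an edge-addition of size $1$. Its initial graph meets $M$, and $s(W_r)+\iota_r\le s$. Apply induction to $W_r$ with $M\cap P_r$ and the core vertex in place of $M$. This set has at most $|M|$ vertices, so we are done.

Now suppose that there is no such edge-addition. Then induction applies to every last graph $W_r$ of slack at most $s$, with its core as $M$. It suffices to find two disjoint $q$-cliques of excess at most $2s$, since one of them has at most $|M|-1$ vertices in $M$.

\begin{claim}
$W$ has a $q$-clique of excess at most $q/10$.
\end{claim}
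Let $\kappa$ be the least size of an edge-addition. By Lemma \ref{lem:KP} and Corollary \ref{cor:Add}, $\kappa\le q^{0.93}$. Take a longest chain of such an edge-addition and put $R=V(W)-P_r$. Then $W[R]$ stays colorable when any $\kappa-1$ edges are added. Let $z\in R$ meet the most edges leaving $R$.

Suppose that at most $\kappa-1$ of these edges miss $z$. Join $z$ to their ends in $R$ and color $R$. Color $W[P_r\cup\{z\}]$ so that the two colorings agree at $z$. Permuting the other colors on $R$ then gives a coloring of $W$, a contradiction.

So among the at least $q$ edges leaving $R$ there are $\kappa-1$ disjoint pairs, each with distinct ends in $R$. Color $R$ so that these ends differ. The resulting extension $W_r$ is spanning, and it leaves an edge of each pair unused. Thus $\kappa-1\le\iota_r$ and $s(W_r)+\iota_r\le s+\kappa-1$. Hence $s(W_r)\le s$, and induction proves the claim.

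\begin{claim}
If $Q$ is a $q$-clique of excess at most $q/10$, then $W-Q$ contains a $q$-clique of excess at most $2s$.
\end{claim}
Let $z$ be the outside neighbor of the low vertices of $Q$, and let $A=Q-N(z)$. Each vertex of $A$ has at least two edges leaving $Q\cup\{z\}$. A chain from $Q\cup\{z\}$ has cost $s+|A|-1$. Each extension uses edges at no more than one vertex of $A$, so $\sum\iota_i\ge2(|A|-r)$. Therefore
\[s(W_r)+\sum\iota_i\le s+|A|-r\le s+\tfrac12\sum\iota_i .\]
So $2s(W_r)+\iota_r\le2s$, and induction proves the claim.

Applying the second claim twice completes the proof.
\end{proof}

\section{Cloning}\label{sec:Clone}

\begin{defn}
Let $Y$ be a set of twins in $G$, let $u\in Y$, and let $y\in N(u)-Y$. To \emph{clone $u$ against $y$}, add a twin $u'$ of $u$ and delete all edges from $y$ to $Y\cup\{u'\}$. Put $d=|N[u]-N[y]|$.
\end{defn}

The new graph is not colorable, since $|Y|$ of the colors on $Y\cup\{u'\}$ differ from the color of $y$. Let $W_0$ be a critical subgraph of it, and put $R=V(W_0)-\{u'\}$. By symmetry $W_0$ contains $Y\cup\{u'\}$. If $y\notin W_0$, then $y$ can play the role of $u'$ after $d$ edges are added to $G[R\cup\{y\}]$. Chains from $R$ have initial graph $W_0$, with $m=|R|$ and $N=n$.

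\begin{lemma}\label{lem:Up}
If $\deg(u)-|Y|\le q-\max\{p,2\}$, then $y\notin W_0$.
\end{lemma}
\begin{proof}
Suppose that $y\in W_0$. Then $e(R)\ge e(W_0)-(\deg(u)-|Y|)$, and $g(n)-g(n-1)=q-p$. If $R\ne V(G)$, Corollary \ref{cor:Cost} gives a chain of negative cost. If $R=V(G)$, then $W_0$ has negative slack, or else $p\ge2$ and $W_0$ is extremal with $n+1$ vertices. All of these are impossible.
\end{proof}

\begin{coro}\label{cor:SmallAdd}
If $p\le q/10$ and $G$ has a $\beta$-clique $K$ with $1\le\beta=O(\log^{10}q)$, then $G$ has an edge-addition of size $O(\beta^6)$.
\end{coro}
\begin{proof}
Apply Lemma \ref{lem:Gadget} with $\theta=3\beta$. We may assume that $F$ is not an edge-addition. Then $W'$ has a spanning critical subgraph, so at most $|F|$ edges were deleted. Hence $K^\circ$ contains a set $Y$ of $q/3$ twins with closed neighborhood $K\cup M$, and $|K\cup M|>q$.

If every vertex of $K$ has excess at most $\theta$, then $K\cup M$ has $O(\beta^3)$ non-edges, and we are done. Otherwise clone $u\in Y$ against $y\in K$ with $\ex(y)>\theta$. By Lemma \ref{lem:Up}, $y\notin W_0$. Since $\deg(y)>\deg(u)$ and $s(W_0)\ge0$, we have $|W_0|<n$. This gives an edge-addition of size at most $d\le|M|$.
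\end{proof}

\begin{lemma}\label{lem:Clone}
Let $Y$ be a cluster, and let $y\in N(Y)-Y$ lie in no larger cluster. Suppose that $\ex(y)<|Y|$ or $|Y|\ge\max\{p,2\}$. Clone $u\in Y$ against $y$. Then $d\ge2$. If $N[u]-\{y\}$ is not a clique, then the following hold for every chain from $R$.
\begin{enumerate}
\item The cost is at most $p-2$, and $d+\ex(y)\ge p$.
\item If $d\le j$, then every graph of the chain has level $0$. The extension containing $y$ has a core of size $j$, and all other cores have size $1$. Not counting unused edges from $y$ to $N[u]$, the cost is at most $d-2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $y\notin W_0$, by its degree or by Lemma \ref{lem:Up}. If $R=V(G)-\{y\}$, then $y$ is low and $W_0$ is extremal with more pairs of twins than $G$. So $|W_0|<n$, and Lemma \ref{lem:No1} gives $d\ge2$.

The $q$ vertices of $N[u]-\{y\}$ lie in $R$, and they receive distinct colors in every coloring of $G[R]$. Suppose that they do not form a clique, so that $|R|>q$. Corollary \ref{cor:Cost} with $t=q$ gives $\cost\le p-1$. The entries sum to $p+1$ modulo $q$, and a large entry has residue $\rho$ with $1\le\rho\le p-1$. It forces $\sigma\ge\rho(p+1-\rho)-1\ge p-1$. Equality would give an extremal graph with $aq+2<n$ vertices. So no entry is large, and $\cost\le p-2$.

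Let the extension containing $y$ have core size $x$. If $x>j$, the entry $q+1-x$ lies between $1$ and $p$, which forces $\sigma\ge p-1$. So $x\le j$. The vertex $y$ has $\ex(y)+d$ neighbors outside $N[u]$ and degree at least $q$ in this extension. Hence $d+\ex(y)\ge q-x\ge p$.

At least $q-d-x$ edges from $y$ to $N[u]$ are unused, so the rest of the cost is at most $x+d-j-2$. Let $d\le j$. Then $x\ge2$. If $x<j$, then $\sigma\ge(x-1)(j-x)\ge j-2$, which is too large. So $x=j$. The other entries now sum to $0$ modulo $q$, and Lemma \ref{lem:Sigma} shows that each is zero.
\end{proof}

\begin{coro}\label{cor:Q}
If a $q$-clique $Q$ of $G$ has $t\ge2$ low vertices, then they form a cluster, $t<p$, and every other vertex of $Q$ has excess at least $t$. In particular, if $p\ge\Lambda$, then no $p$ vertices of a $q$-clique have excess $o(p)$ in total.
\end{coro}
\begin{proof}
The low vertices form a cluster by Observation \ref{obs:Twin}. Since $G\neq K_{q+1}$, the clique $Q$ has other vertices, and each has $d\le1$. Apply Lemma \ref{lem:Clone}.
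\end{proof}

\begin{lemma}\label{lem:T}
Let $p\ge\Lambda$. Suppose that a clique $K$ of size $q-o(p)$ in $G$ contains a set $T$ with $|T|\ge p$ and excess $o(p)$. Then $|T|=p$, and some set of $q+1$ vertices has deficiency $o(p)$ and contains a $q$-clique.
\end{lemma}
\begin{proof}
Choose a low $u\in T$ whose cluster $Y$ is largest. Suppose first that $T\not\subseteq Y$. Choose $y\in T-Y$, low if possible. Then $\ex(y)<|Y|$ and $d+\ex(y)=o(p)$. By Lemma \ref{lem:Clone}, $N[u]-\{y\}$ is a $q$-clique. It contains $T-\{y\}$, so $|T|=p$ by Corollary \ref{cor:Q}. Also $\df(N[u])=d-1$, as required.

Now suppose that $T\subseteq Y$. Choose $y\in N(u)-Y$, in $K$ if possible, and exchange $u$ and $y$ if $y$ lies in a larger cluster. Then $d=o(p)$ and $d\le j$. By Corollary \ref{cor:Q}, $N[u]-\{y\}$ is not a clique, so the second part of Lemma \ref{lem:Clone} applies.

Take the last graph of a chain other than the one containing $y$. Apply Lemma \ref{lem:Leaf} to it, with $M$ equal to its core or to $\{u'\}$. We get a $q$-clique $Q$ of excess at most $2d$ in that graph. It misses $Y$, since otherwise $W_0=K_{q+1}$. It therefore misses $N[u]$, whose other vertices are complete to $Y$. A later extension uses edges at no more than $j$ vertices of $Q$. The other $p$ vertices have excess $o(p)$ in $G$, contrary to Corollary \ref{cor:Q}.
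\end{proof}

\begin{lemma}\label{lem:Swap}
Let $p\ge\Lambda$, $1\le t=o(p)$ and $R\subsetneq V(G)$. Suppose that every extension $W$ of $R$ is spanning, has level $0$ and a core of size $1$ or $j+1$, and satisfies $s(W)+\iota\le t$. Let $K\subseteq R$ be a clique with $|K|\ge q-t$ and $\sum_{v\in K}\max\{0,\deg_{G[R]}(v)-q\}\le t$. Then $|K|<q$. If $j=\Omega(q)$, then $G$ has a set $T$ as in Lemma \ref{lem:T}.
\end{lemma}
\begin{proof}
Put $P=V(G)-R$, and call a vertex of $R$ \emph{exposed} if it has a neighbor in $P$. Color $G[R]$ so that as many colors as possible appear on exposed vertices. At most $j+1+t$ do, and we call the others \emph{free}. Let $W$ be a resulting extension. Each vertex of $K$ has $O(t)$ neighbors in $R-K$, and at least $p-O(t)$ vertices of $K$ have free colors.

Suppose that an exposed $v\in K$ shares its color $c$ with another exposed vertex. Then $v$ cannot exchange colors with a vertex of $K$ that has a free color, by the choice of the coloring. Hence
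\begin{equation}\label{eq:swap}
\text{all but $O(t)$ of the vertices of $K$ with free colors have a neighbor of color $c$ in $R-K$.}
\end{equation}

Suppose that $|K|=q$. The vertices of $K$ without core colors have excess $O(t)$ in $G$. By Corollary \ref{cor:Q}, there are exactly $p-1$ of them, they form a cluster, and the other $j+1$ vertices of $K$ are exposed. The cluster has a single neighbor outside $K$, so at most one color satisfies \eqref{eq:swap}. Thus $W$ becomes $G$-proper when one suitable core vertex is deleted. Lemma \ref{lem:Leaf} gives a $q$-clique avoiding that vertex, and hence with $p$ vertices in $P$. Those vertices lie in a $q$-clique of $G$ and have excess $O(t)$, contrary to Corollary \ref{cor:Q}.

Now let $j=\Omega(q)$. If $p$ vertices of $K$ are unexposed, they form $T$. Otherwise at least $j-t$ are exposed, and the core has size $j+1$. Only $O(t)$ colors satisfy \eqref{eq:swap}. So, outside a nonempty set $M$ of $O(t)$ core vertices, each core vertex has a single exposed vertex in its class, and this vertex lies in $K$. Then $W-M$ is $G$-proper. Lemma \ref{lem:Leaf} gives a clique of $G$ with at least $q+1-|M|$ vertices. At least $p$ of them lie in $P$, and these form $T$.
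\end{proof}

\begin{lemma}\label{lem:NoLow}
If $p<\Lambda$, then the low vertices of $G$ are covered by $20p$ independent sets.
\end{lemma}
\begin{proof}
By a theorem of Gallai \cite{Gallai}, every block of the subgraph induced by the low vertices is a clique or an odd cycle. So it suffices to exclude a clique of $20p$ low vertices. Given one, we can choose $u$ and $y$ as in Lemma \ref{lem:Clone} with $|N[u]\cap N[y]|\ge20p$ and with $20p-1$ low vertices in $N[u]-\{y\}$. By Corollary \ref{cor:Q}, this last set is not a clique. Take a longest chain from $R$.

If $y\notin P_r$, then Lemma \ref{lem:Leaf} gives a $q$-clique in $P_r$ with $q-3p$ low vertices, contrary to Corollary \ref{cor:Q}. So $y\in P_r$. Put $R^*=V(G)-P_r$. Lemma \ref{lem:Leaf} applied to $W_{r-1}$ gives a $q$-clique $Q\subseteq R^*$ with at most $q+3p$ edges to $R^*-Q$, and at most $3p+1$ of them at any vertex. Moreover $|Q\cap N[u]|\le2p$, since each such vertex is adjacent to both $u$ and $u'$ in $W_0$. By Corollary \ref{cor:Q}, all but $4p$ vertices of $Q$ have a neighbor in $P_r$.

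Color $G[R^*]$. Call a color \emph{dominant} if $0.6q$ vertices of $Q$ see it in $R^*-Q$. At most one color is dominant. A vertex of $Q\cap N[u]$ with any other color could exchange colors with a vertex of $Q-N[u]$. This would repeat a color on $N[u]-\{y\}$, which is impossible. So permuting the nondominant colors on $Q$ does not affect $N[u]$.

By Hall's theorem, we can permute them so that each of these vertices with no neighbor in $P_r$ receives a color used on $N(y)\cap N[u]$. Now at least $q-1$ colors have an edge to $P_r$, while the core has size $j$. So $\iota_r\ge p-1$, contrary to Lemma \ref{lem:Clone}.
\end{proof}

\section{Decomposition into Cliques}\label{sec:Dec}

The decomposition in this section is in the spirit of Reed's \cite{Reed}, but its error is proportional to the total excess. The technique of moving an uncolored vertex goes back to Mozhan \cite{Mozhan}. For a critical graph $W$ with $|W|\le q^2$, put
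\[\xi=\frac1q\sum_v\big(\ex(v)+\log q\big).\]

\begin{lemma}\label{lem:Cherry}
Let $V_0$ be the set of vertices of excess at most $q$. Then $W[V_0]$ has $O(\xi q^2)$ induced paths on three vertices.
\end{lemma}
\begin{proof}
Give $v$ the weight $\pi(v)=\ex(v)+\log q$. It suffices to show that every nonempty $A\subseteq V_0$ has a vertex $v$ in $O(q\pi(v))$ such paths of $W[A]$, since we can then delete the vertices one at a time.

Fix $v_0\in A$ and a coloring $\phi$ of $W-v_0$. A neighbor of $u$ is \emph{solo} if no other neighbor of $u$ has its color. A \emph{route} is a path $v_0v_1\dots v_i$ in $A$ in which $v_1,\dots,v_i$ have distinct colors and each is a solo neighbor of its predecessor. Moving each color one step back along a route gives a coloring of $W-v_i$, in which $v_i$ must see every color. So if $i=O(\log q)$, then $v_i$ has $O(\pi(v_i))$ non-solo neighbors under $\phi$.

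Let $A_i$ be the set of ends of routes of length at most $i$. The total weight is at most $2q^3$, so $\pi(A_{i+3})\le2\pi(A_i)$ for some $i=O(\log q)$. We count induced paths $xyz$ in $A$ with $x\in A_{i+1}$, fixing a route to each $x$. There are $O(q\pi(A_{i+2}))$ paths that do not extend this route. If $xyz$ does extend it, then after the shift $z$ sees the color $\phi(y)$, and not on the route. So $y$ is a non-solo neighbor of $z$. There are $O(q\pi(A_{i+3}))$ such paths.

All but $O(q\pi(y))$ of the paths with middle vertex $y\in A_i$ have an end in $A_{i+1}$. So $O(q\pi(A_i))$ paths meet $A_i$, and some vertex of $A_i$ is as required.
\end{proof}

\begin{lemma}\label{lem:Dec}
There are disjoint cliques $K_i$ covering all but $O(\xi)$ vertices of $W$, and numbers $1\le c_i\le q/10$, such that $|K_i|\ge q-c_i$, $\partial(K_i)\le c_iq$ and $\sum c_i=O(\xi)$.
\end{lemma}
\begin{proof}
Only $O(\xi)$ vertices and $O(\xi q)$ edges lie outside $W[V_0]$. For $v\in V_0$, let $c(v)$ be the sum of $1+\ex(v)$, the number of neighbors of $v$ outside $V_0$, and $1/q$ times the number of paths from Lemma \ref{lem:Cherry} that contain $v$. Then $\sum c(v)=O(\xi q)$.

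The set $N_v=N[v]\cap V_0$ has $q+O(c(v))$ vertices, at most $c(v)q$ non-edges, and at most $c(v)q$ edges to $V_0-N_v$. So $D_v=\{u\in N_v:|N_u\triangle N_v|\le q/10^4\}$ misses only $O(c(v))$ vertices of $N_v$.

Fix a small constant $\eps$, and process the vertices with $c(v)\le\eps q$ in increasing order of $c$. Make $v$ a \emph{pivot} if $|N_v\cap N_{v'}|<q/2$ for every earlier pivot $v'$. Otherwise assign it to a pivot $v'$ for which this fails. The sets $D_v$ of the pivots are disjoint, and only $O(c(v))$ of the vertices assigned to $v$ lie outside $D_v$. Every $u\in D_v$ has $c(u)\ge c(v)$, unless it is assigned to another pivot. Summing over the pivots $v$,
\[\sum_v c(v)|D_v|\le\sum_{u\in V_0}c(u)+\eps q\cdot O\Big(\sum_vc(v)\Big).\]
Hence $\sum_vc(v)=O(\xi)$, and the sets $D_v$ cover all but $O(\xi)$ vertices.

Remove from these sets the $O(\xi)$ vertices with more than $q/10^4$ neighbors outside $V_0$. The remaining sets satisfy the required bounds for some numbers $c_i$ with sum $O(\xi)$, and they have average excess $O(c_i)$. Discard those for which $c_i$ exceeds a small constant times $q$. Apply Lemma \ref{lem:Match} to the others, and multiply each $c_i$ by a constant.
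\end{proof}

\begin{lemma}\label{lem:Pair}
If $j=o(q)$ and $a\le q/\log^2q$, then $G$ has two nonadjacent vertices with $q/2$ common neighbors.
\end{lemma}
\begin{proof}
Here $\xi=o(q)$. Remove from each $K_i$ the vertices with more than $q/100$ neighbors outside it. This leaves $o(q)$ uncovered vertices, which we give distinct colors. If the lemma fails, then $K_i$ and the uncovered vertices with $0.8q$ neighbors in $K_i$ form a clique, which has at most $q$ vertices. So we can choose $\Gamma_i$ to avoid the colors of those vertices. Lemma \ref{lem:Haxell} with $\Delta=q/100$ then colors $G$.
\end{proof}

\begin{lemma}\label{lem:Moderate}
Let $W$ be critical of level $\ell<\Lambda$, with $|W|\le2q^{1.01}$ and $e(W)\le g(|W|-1)+o(q)$. Then at most $\ell q+o(q)$ vertices of $W$ are not low, every independent set has at most $q^{0.02}$ vertices, and $W\ne G$.
\end{lemma}
\begin{proof}
Write $|W|=bq+\ell+1$. We have $\xi=O(q^{0.011})$, so Lemma \ref{lem:Dec} gives exactly $b$ cliques, and the bound on independent sets follows. Add the uncovered vertices to these cliques to form $b$ blocks with as few cross edges as possible. Then $\mu=O(\xi)$. By Lemma \ref{lem:Flex}, every vertex has $q-O(q^{0.51})$ neighbors in its own block. So the blocks contain $O(q^{0.53})$ non-edges, and there are at most $(b-1)q+o(q)$ cross edges. If $W=G$, this error term is $O(q^{0.53})$.

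Consider any partition of $V(W)$ into at least two unions of blocks. Color each part, identify its color classes, and complete them to a $q$-clique. Give distinct colors to the $O(b\sqrt q)$ vertices with more than $\sqrt q$ neighbors outside their own clique. This coloring does not extend. By Lemma \ref{lem:Haxell}, one of these vertices is adjacent to all but $O(b\sqrt q)$ vertices of another clique. So an independent set in one part has $q-O(b\sqrt q)$ edges to another part.

Starting from the blocks, merge two such parts repeatedly. The $b-1$ steps account for $(b-1)q-O(q^{0.52})$ distinct cross edges. The vertices of the independent sets used therefore have excess at least $(b-1)q-o(q)$ in total. The excess of $W$ is at most $(b-1+\ell)q+o(q)$, which proves the first assertion.

Suppose that $W=G$, so $b\ge2$. The last step gives a cut $(A,B)$ with at most $q+q^{0.6}$ edges. Colorings of $A$ and $B$ cannot be combined by permuting colors. By Hall's theorem, for some $x$ there are $x$ classes in $A$ and $q+1-x$ classes in $B$ with an edge between every such pair. This forces $x\in\{1,q\}$. So for one side, say $A$, every coloring has a class meeting at least $q$ edges of the cut. Some vertex $z$ of such a class meets $q^{0.9}$ of them. Hence, in every coloring of $A$, the class of $z$ meets all but $q^{0.6}$ edges of the cut.

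Let $uv$ be an edge of the cut with $u\in A-\{z\}$. In every coloring of $G-uv$, the vertices $u$ and $v$ have the color of $z$. Otherwise, permuting the other colors on $A$ would give a coloring of $G$. So $G-uv+zv$ is not colorable. By Lemma \ref{lem:No1} its critical subgraph is spanning, so it is itself extremal. The class of $z$ still has the property above, and we can repeat the step. Eventually $z$ is a cutvertex of a critical graph, a contradiction.
\end{proof}

\section{Blocks}\label{sec:Blocks}

The goal of this section is Lemma \ref{lem:Count}, which finds an $O(1)$-clique when Lemma \ref{lem:KP} is too weak.

Let $V_1,\dots,V_h$ be disjoint nonempty sets in $G$, and let $V_{h+1}$ be the rest. Suppose that at least $g(|V_i|)+t_i$ edges lie inside $V_i$ or join it to earlier sets, for each $i\le h$. Then Corollary \ref{cor:Cost} gives
\begin{equation}\label{eq:Tight}
\sum t_i+\sigma(|V_1|,\dots,|V_{h+1}|)\le0 .
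\end{equation}
An \emph{almost-clique} is a set of $q-o(q)$ vertices with $o(q^2)$ non-edges.

\begin{lemma}\label{lem:Structure}
Suppose that $p$ and $j$ are $\Omega(q)$ and $a\le q/\log^2q$. Then $V(G)$ has a partition into blocks $B_1,\dots,B_a$ with $o(q^2)$ cross edges such that the following hold.
\begin{enumerate}
\item $\sum_{i\ge2}\big||B_i|-q\big|=o(q)$, and $B_2,\dots,B_a$ contain $o(q^2)$ non-edges in total.
\item Apart from $o(q)$ vertices, $B_1$ consists of disjoint sets $Y,Y',Z$ with $|Z|=j+o(q)$. The sets $Y\cup Z$ and $Y'\cup Z$ are almost-cliques, and $e(Y,Y')=o(q^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\xi=O(q)$. Take $K_i$ and $c_i$ from Lemma \ref{lem:Dec}. There are at most $2a=o(q)$ cliques.

\begin{claim}\label{clm:Poor}
For each $\eps>0$ there are a constant $C$ and disjoint sets $B_i$ covering all but $Cq$ vertices, with $\sum\big||B_i|-q\big|\le\eps q$ and at most $\eps q^2$ non-edges in total. Each vertex of $B_i$ has at least $(1-\eps)q$ neighbors in $B_i$, and at most $\eps q^2$ edges join $B_i$ to any $q$ other vertices.
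\end{claim}
Take constants $\eps\gg\eps_1\gg\gamma_1\gg\gamma_2$ such that the $c_i$ in $(\gamma_2q,\gamma_1q]$ sum to at most $\eps_1q$. This is possible by the pigeonhole principle. Call $K_i$ \emph{poor} if $c_i\le\gamma_2q$. For a poor clique, let $K_i^\circ$ consist of its vertices with at most $\eps_1q/100$ neighbors outside $K_i$. Let $S$ consist of the uncovered vertices, the cliques with $c_i>\gamma_1q$, and the sets $K_i-K_i^\circ$. Then $|S|\le Cq$, where $C$ does not depend on $\gamma_2$. A \emph{member} of a poor clique is a vertex of $S$ with at least $(1-\eps_1)q$ neighbors in $K_i^\circ$.

We build a set $R$ in steps, in order to apply \eqref{eq:Tight}. First add the cliques with $\gamma_2q<c_i\le\gamma_1q$ as sets $B_i$. Their terms $t_i$ sum to $-O(\eps_1q^2)$. While some $K_i^\circ$ has not been added, color $G[R]$. For each such clique, let $h_i$ be the number of its members outside $R\cup K_i$, plus the number of colors that are absent from $K_i$ and seen by at least $(1-\eps_1)q$ vertices of $K_i^\circ$. Note that $h_i\le2c_i$.

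Suppose that $h_i\ge q-|K_i|$ for some $i$. Add the set $B_i$ consisting of $K_i^\circ$ and its members outside $R$. It has at most $|K_i|+h_i$ vertices. The edges at $K_i^\circ$ show that this step adds at least
\[q^2/2+q(|K_i|+h_i-q)-O(\eps_1c_iq+q)\ge g(|B_i|)-O(\eps_1c_iq+q)\]
edges.

Otherwise we impose constraints on $S-R$. Fix once and for all a partition of $S$ into groups of size about $\eps_1q/C$, and make each group a clique. Then an independent set has at most $2C^2/\eps_1$ vertices in $S$. Put $L=8C^2/\eps_1^2$. For each remaining poor clique, make the vertices of $S-R$ with at least $q/L$ neighbors in $K_i^\circ$ pairwise adjacent. Also forbid on them each color that has at least $\eps_1q/4$ edges from $R$ to $K_i^\circ$.

Suppose that $S-R$ could be colored under these constraints. A color that is absent from $K_i$ and seen by all but $\eps_1q/10$ vertices of $K_i^\circ$ would then be counted by $h_i$, either directly or through a member. So Lemma \ref{lem:Haxell} would color $G$.

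Thus, if we identify the color classes of $R$ to a clique and represent the constraints by edges, we find a critical graph on this clique and $S-R$. It has at most $aq+1$ vertices, as it misses some $K_i^\circ$ and $j=\Omega(q)$. Add its set $P$ of vertices in $S-R$ to $R$. Counting constraint edges, this adds at least $g(|P|)$ edges if the critical graph meets the clique. Otherwise it adds at least $g(|P|)-q$, and this happens at most $C$ times.

Over all steps, the number of constraint edges counted is at most $\eps_1q^2+\sum O(L^2c_i^2)$, with the sum over the poor cliques. This is $O(\eps_1q^2)$, since $\gamma_2$ is small. So \eqref{eq:Tight} gives $\sigma=O(\eps_1q^2)$, and Lemma \ref{lem:Sigma} gives $\sum\big||B_i|-q\big|=O(\eps_1q)$. The other properties follow from the definition of a member and the bound on $\partial(K_i)$. This proves the claim.

\begin{claim}\label{clm:Kempe}
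Every vertex $v$ has excess at least $p-o(q)$, or has at least $q-\ex(v)-o(q)$ neighbors in an almost-clique.
\end{claim}
Apply Claim \ref{clm:Poor} with $\eps$ tending to $0$ so slowly that every quantity bounded in terms of $\eps$ and $C$ below is $o(q)$. Put $R_0=\bigcup B_i$ and $S=V(G)-R_0$. By \eqref{eq:Tight}, only $o(q^2)$ edges join distinct sets $B_i$. We may assume that $v\in S$ and $\ex(v)\le p-\Omega(q)$. Color $G-v$, and put $\eta=\eps/C$.

Let $A_0=\emptyset$. Let $A_{i+1}$ be the set of $u\in S-\{v\}$ for which at least $\eta q$ colors appear in $N[u]$ only on vertices of $A_i$, if at all. Choose $i\le C/\eta$ with $|A_{i+1}-A_i|\le\eta q$. Put $A=A_i$ and $H=G-A-v$, and call the vertices of $S$ in $H$ \emph{frozen}.

We can recolor any bounded set of vertices of $A$, avoiding any bounded set of colors and changing nothing in $H$. To recolor $u\in A_{l+1}$, reserve one of its $\eta q$ colors that has not been reserved before and appears at most $2C/\eta$ times on $S$. Then recursively recolor the neighbors of $u$ with this color, all of which lie in $A_l$. Only boundedly many vertices are affected. In particular, $v$ sees all but $\eta q$ colors in $H$, as otherwise we could color it.

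Let $m_\alpha$ be the number of frozen vertices of color $\alpha$, and let $n_h$ be the number of colors with $m_\alpha\ge h$. There are only $o(q^2)$ pairs of a frozen vertex and a color that it does not see in $H$. So, up to $o(q^2)$, the number of edges of $H$ meeting frozen vertices is at least
\[\sum_{\{\alpha,\alpha'\}}\max\{m_\alpha,m_{\alpha'}\}=\sum_h\left(n_hq-\binom{n_h+1}2\right)=\sum_hg(n_h)-o(q^2).\]
By \eqref{eq:Tight} this count is tight up to $o(q^2)$, and Lemma \ref{lem:Sigma} applies to the list containing the $n_h$. So, after discarding $o(q)$ colors, either all $m_\alpha$ are equal, or $p+o(q)$ of them exceed the others by one. Call the colors with the larger value \emph{major}; in the first case all colors are major.

It also follows that all but $o(q^2)$ pairs of colors are \emph{regular} in the following sense. Each of the two colors appears at most $C/\eps$ times on $S$, and no edge between them joins distinct sets $B_i$. Moreover, whenever the colors are named so that $m_\alpha\ge m_{\alpha'}$, each frozen vertex of color $\alpha$ has exactly one neighbor of color $\alpha'$ in $H$, and no frozen vertex of color $\alpha'$ has a neighbor of color $\alpha$ in $R_0$. So each component of $H$ on a regular pair is either a star of frozen vertices, or lies in one $B_i$ apart from frozen leaves.

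Let $N$ be the set of solo neighbors of $v$ in $H$, so $|N|\ge q-\ex(v)-o(q)$. Two vertices of $N$ whose colors form a regular pair lie in one such component. Otherwise we clear both colors from $A$, exchange them on a component, and color $v$.

Suppose that $|N\cap R_0|=\Omega(q)$. Then almost all of these vertices lie in one $B_i$, and almost all frozen vertices of $N$ have $\Omega(q)$ neighbors in $B_i$. By Claim \ref{clm:Poor} there are only $o(q)$ of the latter, so $B_i$ is the required almost-clique.

Otherwise almost all of $N$ is frozen, and almost all pairs in $N$ are adjacent. Since $\ex(v)\le p-\Omega(q)$, there are $\Omega(q)$ major colors on $N$. Choose a frozen $u\in N$ that is adjacent to almost all of $N$ and whose color is major and lies in $q-o(q)$ regular pairs. Then $u$ has $q-o(q)$ solo neighbors in $H$. Repeat the argument for $u$, each time also clearing its color from $A$ and giving that color to $v$. The solo neighbors of $u$ include almost all of $N$, so they form the required almost-clique. This proves the claim.

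\medskip
Now apply Claim \ref{clm:Poor} again. Let $\eps$ and $\eta\gg\eps$ tend to $0$ so slowly that the errors in Claim \ref{clm:Kempe} remain negligible after multiplication by $C/\eta$. Start with $\bigcup B_i$. While some almost-clique from Claim \ref{clm:Kempe} has $y\ge\eta q$ uncovered vertices, add these as a new part. This adds at least $g(y)$ edges, up to the error of the almost-clique. Let $S$ be the set left at the end.

By \eqref{eq:Tight} and Lemma \ref{lem:Sigma}, every part has size $q+o(q)$ with at most one exception, which has size $p+o(q)$. Also $e^*(S)\le g(|S|)+o(q^2)$, and $|S|$ is within $o(q)$ of $0$ or $p$ modulo $q$.

For $v\in S$, the sum of $\ex(v)$ and the number of neighbors of $v$ outside $S$ is at least $p-o(q)$. So $2e^*(S)\ge|S|(q+p-o(q))$. Comparing with $g(|S|)$ shows that $|S|$ is $o(q)$ or $p+o(q)$. In the latter case, $e^*(S)\ge\sum_{v\in S}\deg(v)-\binom{|S|}2$ shows that almost all vertices of $S$ have excess $o(q)$. These have $q-o(q)$ neighbors outside $S$, so $e^*(S)\ge pq-o(q^2)$, which is too large. Thus $|S|=o(q)$.

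So there is an exceptional part $Y$, lying in an almost-clique $Y\cup Z$ with $Z$ in earlier parts. By \eqref{eq:Tight}, only $o(q^2)$ edges between parts do not join $Y$ to $Z$. Hence almost all of $Z$ lies in a single part, which we write as $Y'\cup Z$. Merge this part with $Y$ and $S$ to form $B_1$.
\end{proof}

\begin{lemma}\label{lem:Count}
If $j=\Omega(q)$ and $a\le p/\log^2q$, then $G$ has an $O(1)$-clique.
\end{lemma}
\begin{proof}
If $p=\Omega(q)$, take the blocks of Lemma \ref{lem:Structure} and call $B_1$ \emph{wide}. If $p=o(q)$, then $\xi=O(p)$, and we form $a$ blocks by adding the uncovered vertices to the cliques of Lemma \ref{lem:Dec}. Blocks that are not wide are \emph{narrow}.

All but $o(q)$ vertices have $q-o(q)$ neighbors in their own block. Move the exceptions so as to minimize the number of cross edges. By Lemma \ref{lem:Flex}, every vertex now has $q-o(q)$ neighbors in its own block. Put $\mu_i=1+\partial(B_i)/q$ and $\rho_i=|B_i|-q$. Then $\sum\mu_i\le2\mu=o(q)$.

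Fix a constant $\eps>0$ with $\eps q\le j/10$. Let $H_i$ be the set of vertices of $B_i$ with at least $\eps q/3$ cross edges, so $|H_i|=O(\mu_i)$. By Lemma \ref{lem:Flex}, every other vertex of $B_i$ has $q-O(\mu)$ neighbors in $B_i$.

Color $G-(B_i-H_i)$. Let $X_i$ consist of the colors on $H_i$, together with the $y_i$ further colors that are seen by at least $(1-\eps)q$ vertices of $B_i-H_i$. Then $|X_i|=O(\mu_i)$. Form $B_i^+$ from $G[B_i-H_i]$ by adding $X_i$ as a clique and joining each color to the vertices that see it. Put $\rho_i^+=|B_i^+|-q$.

\begin{claim}\label{clm:Nu}
Every matching in the complement of $B_i^+$ has fewer than $\rho_i^+$ edges.
\end{claim}
Otherwise $B_i^+$ has a coloring with classes of size at most two. A class that misses $X_i$ sees fewer than $2\eps q/3$ colors outside $X_i$, and each such color is seen by fewer than $(1-\eps)q$ classes. By Hall's theorem these classes can be given distinct colors outside $X_i$, which colors $G$. This proves the claim.

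\medskip
In particular, each narrow block contains a clique on all but $o(q)$ of its vertices. So does $Z$, since $Y$ can be almost perfectly matched to $Y'$ in the complement. So do $Y$ and $Y'$, by Lemma \ref{lem:Match}.

Let $L\to\infty$ with $L\mu=o(q)$. Call a vertex of $B_i$ \emph{light} if it lies in one of these cliques and has at most $L\mu_i$ cross edges. In the wide block we also require its neighborhood to be within $o(q)$ of $Y\cup Z$, $Y'\cup Z$ or $B_1$, according as it lies in $Y$, $Y'$ or $Z$. Each block has $o(q)$ vertices that are not light. An independent set of light vertices meets $o(q)$ cross edges. Let $D$ be the set of light vertices of $Y\cup Y'$, with $D=\emptyset$ if no block is wide.

\begin{claim}
$\mu=O(a)$.
\end{claim}
Each block $B_i$ \emph{claims} the following edges of $G$.
\begin{itemize}
\item One representative for each edge of $B_i^+$ not inside $X_i$, chosen inside $B_i$ when possible.
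\item The remaining edges from $H_i$ to light vertices of $B_i-D$.
\item For the wide block, $\max\{0,q-\deg_{B_1^+}(u)\}$ further edges at each $u\in D$. Let $\Theta$ be their number.
\end{itemize}

By Vizing's theorem, a graph of maximum degree $\Delta$ and matching number $\nu$ has at most $(\Delta+1)\nu$ edges. We apply this to the complement of $B_i^+$, in which a vertex $u$ has degree $\rho_i^+-1+q-\deg_{B_i^+}(u)$.

First delete at most $\eps qy_i+o(\mu_iq)$ edges at $X_i$ to reduce the degrees there below $\rho_i^+$. In the wide block, deleting $\Theta+o(\mu q)$ more edges reduces all degrees below $\rho_1^+$. In a narrow block the degrees are already $\rho_i^++O(\mu)$, and the numbers $\rho_i^+$ of the narrow blocks sum to $o(q)$. Note also that $\binom{q+\rho}2-\rho^2=g(q+\rho)-O(q)$ for $1\le\rho\le q$.

Next, $|B_i^+|$ falls short of $|B_i|+y_i$ by the number of repetitions of colors on $H_i$. Up to an error $o(\mu_iq)$, each repetition gives $j$ claimed edges of the second kind in the wide block, and $q$ in a narrow block. This matches the increment of $g$. Altogether, the number of claims is at least
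\[\sum_ig(|B_i|+y_i)-\eps q\sum_i y_i-O(aq)-o(\mu q).\]

Only $o(\mu q)$ edges are claimed twice. Indeed, for each color in $X_i$, only $o(q)$ representatives have a light end outside $B_i$, and only $o(q)$ have an end in $B_i-H_i$ that is not light. Every edge claimed twice is of one of these two types for one of its blocks.

Let $U$ be the number of unclaimed cross edges. We have $e(G)\le g(n)$, while
\[\sum g(|B_i|+y_i)\ge g\Big(n+\sum y_i\Big)\ge g(n)+(j-o(q))\sum y_i .\]
It follows that $q\sum y_i+U\le E$, where $E=O(aq)+o(\mu q)$.

A narrow block claims $O(qy_i)+o(\mu_iq)$ cross edges. So if all blocks are narrow, then $\mu q=O(E)$, as required. Suppose that $B_1$ is wide. It claims no cross edge at $H_1$, so $q|H_1|=O(E)$. It claims $O(q|X_1|)+\Theta$ cross edges, and the last $\Theta$ of them meet $D$. Thus $\mu'q=O(E)$, in the notation of Lemma \ref{lem:Flex}.

Let $w\in D$. Color $G-w$ so that as few vertices of $D$ as possible use colors of the light vertices of $Z$. If $j/5$ vertices of $Y\cap D$ did, then any one of them could be recolored to avoid those colors. The same holds for $Y'$. So at least $j/2$ colors are omitted on $D$. Lemma \ref{lem:Flex} now gives $\Theta=O(q\mu'+q|H_1|)=O(E)$. Again $\mu q=O(E)$, which proves the claim.

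\medskip
Since $\sum\rho_i=p+1$, $\rho_i\ge-2\mu_i$ and $a\ge2$, some narrow block has $\mu_i=O(1)$ and $\rho_i\le2p/3$. Put $B=B_i-H_i$ and $\rho=|B|-q$. The complement of $G[B]$ has matching number at most $\rho+O(1)$ and maximum degree at most $\rho+O(a)$.

Suppose that $\rho\ge2$. Then $g(|B|-1)=\binom{|B|}2-(\rho-1)^2-2$, so $\df(B)=O(a\rho)$. But a chain from $B$ costs at least $\sigma(\rho-1,p-\rho+1)=\Omega(p\rho)$, which contradicts Corollary \ref{cor:Cost}. So $\rho\le1$. Deleting a maximal matching of the complement from $B$ leaves an $O(1)$-clique.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:Proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
We derive a contradiction in each of three cases.

\medskip\noindent\textit{Case 1. $p\ge\Lambda$ and $j=\Omega(q)$.}

The graph $G$ has an $O(\log^{10}q)$-clique, by Lemma \ref{lem:KP} if $a\ge p/\log^2q$ and by Lemma \ref{lem:Count} otherwise. By Corollaries \ref{cor:Add} and \ref{cor:SmallAdd}, it has an edge-addition $F$ of size $o(p)$. Take a longest chain of $F$. Its cost is $o(p)$, so exactly one entry is nonzero.

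This entry is $|W_r|-1$ or $q+1-x_r$. Otherwise Lemma \ref{lem:Leaf} gives a $q$-clique of excess $o(p)$ in $P_r$, contrary to Corollary \ref{cor:Q}. So $W_{r-1}$ has level $0$. Apply Lemma \ref{lem:Leaf} to it, with $M$ equal to its core or, if $r=1$, to the set of ends of $F$. We get a clique $K$ that satisfies Lemma \ref{lem:Swap} with $R=V(G)-P_r$.

By Lemmas \ref{lem:Swap} and \ref{lem:T}, some set of $q+1$ vertices has deficiency $o(p)$ and contains a $q$-clique $Q$. Repeat the argument with a longest chain from this set. This time $K$ has $q$ vertices: it is $Q$ if $r=1$, and otherwise it comes from Lemma \ref{lem:Leaf} with $|M|=1$. This contradicts Lemma \ref{lem:Swap}.

\medskip\noindent\textit{Case 2. $j=o(q)$.}

We first find nonadjacent vertices $x,y$ whose identification gives a graph with a non-spanning critical subgraph $W_0$. Any nonadjacent pair with $q/2$ common neighbors will do, since a spanning critical subgraph would have negative slack. So will two nonadjacent neighbors of a low vertex. By Lemmas \ref{lem:Pair} and \ref{lem:KP} and Corollary \ref{cor:Add}, we may therefore assume that $G$ has an edge-addition of size $o(\Lambda)$, and we look for a low vertex.

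Take a chain of this edge-addition. If none of its graphs has level $0$, then Lemma \ref{lem:Sigma} shows that $j<\Lambda$ and that the last graph has level $q-j'$ with $0<j'<j$. That graph has average excess $O(\Lambda)$, so it has an edge-addition of size at most $q^{0.93}$, and we repeat the step there. After fewer than $\Lambda$ steps we reach a graph of level $0$ and slack $o(q)$. It becomes $G$-proper when $o(q)$ vertices are deleted, so Lemma \ref{lem:Leaf} gives a clique of size $q-o(q)$ in it. All the cores and incompletenesses involved sum to $o(q)$. So most vertices of this clique are low in $G$, as required.

Let $R$ be $V(W_0)$ with $x,y$ restored. Take a chain from $R$ with initial graph $W_0$, so $m=|R|-2$ and $N=n-2$. Its cost is at most $j$. A large entry would have residue between $1$ and $p-2$ and force $\sigma\ge p-3$. So the cost is at most $j-1$, and by Lemma \ref{lem:Sigma} exactly one entry is nonzero. Apply Lemma \ref{lem:Leaf} to the last graph to which that entry does not belong, with $M$ a single identified vertex. At most one extension comes later, and its core has size at most $j+2$. So $G$ has a $q$-clique $Q$ with $q-h$ low vertices, where $h=o(q)$.

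By Corollary \ref{cor:Q}, the low vertices of $Q$ have a common outside neighbor $z$, and the other $h$ vertices have excess at least $q-h$. Take a longest chain from $Q\cup\{z\}$. This set has deficiency at most $h-1$, so the cost is at most $h-2$. Each of the $h$ vertices must meet a used edge, so $\sum x_i\ge h$.

If some $W_i$ had nonzero level, then Lemma \ref{lem:Sigma} would give $\sigma\ge\sum(x_i-1)$, and the cost would be at least $h-1$. So all the $W_i$ have level $0$, and $\sum(x_i-1)=j$. Lemma \ref{lem:Leaf} gives a clique in $P_r$ with at least $q+1-x_r\ge p$ vertices and excess $o(q)$. By Lemma \ref{lem:T}, $x_r=j+1$, and so all earlier cores have size $1$.

This holds for every longest chain, so $V(G)-P_r$ satisfies the hypothesis of Lemma \ref{lem:Swap}. It contains a suitable $q$-clique $K$, namely $Q$ if $r=1$, and otherwise the clique given by Lemma \ref{lem:Leaf} in $W_{r-1}$. This contradicts Lemma \ref{lem:Swap}.

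\medskip\noindent\textit{Case 3. $p<\Lambda$.}

By Lemma \ref{lem:Moderate}, $n>q^{1.01}$. We construct a sequence of critical graphs $W$, each with more than $q^{1.01}/2$ vertices, level $\ell\le p$, and a set $M$ of \emph{marked} vertices. After $t$ steps the following will hold.
\begin{enumerate}
\item $s(W)\le tq^{0.93}$, and $W-M$ is $G$-proper if $t\geq1$.
\item The unmarked low vertices of $W$ are covered by $(t+1)\Lambda^4$ independent sets.
\item $|M|/q+6p\ell\le6p^2-t/5$.
\end{enumerate}
By Lemma \ref{lem:NoLow} we can start with $W=G$ and $M=\emptyset$. The third condition forces $t\le30p^2$, so it suffices to show that another step is always possible.

If $|W|\le q^{1.01}$, then Lemma \ref{lem:Moderate} and the last two conditions give $|W|=O(p^2q)$, which is false. So $|W|>q^{1.01}$. Take an edge-addition $F$ in $W$ of size at most $q^{0.93}$, and a chain of it. The cost is $o(q)$, so the residues of the entries sum to $\ell$. In particular, all but at most $p$ cores have size $1$, and every piece with such a core has at least $q$ vertices.

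Let $S=P_l\cup\dots\cup P_r$ with $l\ge1$ and $|S|\le q^{1.01}$. By Lemma \ref{lem:Moderate}, independent subsets of $S$ have at most $q^{0.04}$ vertices. So $S$ contains at most $|M\cap S|+o(q)$ low vertices of $W$. Also $e^*(S)\le g(|S|)+o(q)$, and $|S|$ has residue at most $p$. Hence
\begin{equation}\label{eq:Boundary}
\partial(S)=2e^*(S)-\sum_{v\in S}\deg(v)\le|M\cap S|+(p+1)q=O(p^2q).
\end{equation}

By Lemma \ref{lem:Moderate} again, all but $pq+o(|S|+pq)$ vertices of $S$ are low in their own extension. Each such vertex is low in $W$, meets an unused edge, or meets an edge used by a later extension. A later core of size $1$ accounts for an independent set. Each of the at most $p$ larger cores accounts for $O(p^2q)$ vertices, by \eqref{eq:Boundary}. It follows that $|S|=O(p^3q)$.

Now let $i$ be the largest index with $|P_i\cup\dots\cup P_r|>q^{1.01}$, and let $S=P_{i+1}\cup\dots\cup P_r$. Then $|S|=O(p^3q)$, so $|W_i|>q^{1.01}/2$. The next graph is $W_i$. In it we mark $M\cap P_i$, the core, the ends of $F$, and the ends of all edges counted by the $\iota_l$. The first condition holds.

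If $W_i$ has level less than $\ell$, mark also every vertex with a neighbor in $S$. Then every unmarked low vertex of $W_i$ is low in $W$. By \eqref{eq:Boundary}, $|M|/q$ grows by at most $p+3$, while $6p\ell$ drops by at least $6p$. So all three conditions hold.

Otherwise $W_i$ has level $\ell$, all other graphs of the chain have level $0$, and all cores have size $1$. The $O(p^3)$ later extensions each add one independent set to the second condition. Let $W_l$ be the last graph of the chain other than $W_i$. If $|M\cap P_l|<q/4$, then Lemma \ref{lem:Leaf} gives a clique of $q/2$ unmarked vertices that are low in $W$, contrary to the second condition. So $|M\cap P_l|\ge q/4$, and $|M|/q$ drops by at least $1/4-o(1)$. Again all three conditions hold.

\medskip
All three cases are impossible, so $f_k(n)\ge g(n-1)+1$ for all sufficiently large $k$.
\end{proof}

\end{document}
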